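\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\C{\mathbb{C}}
\def\L{\mathbb{L}}
\def\HH{\mathbb{H}}
\def\PP{\mathsf{P}}
\def\JH{J_{\mathbb{H}}}
\def\vphi{\varphi}
\def\z{\zeta}
\def\la{\lambda}
\def\go{\mathfrak{o}}
\def\cB{\mathcal{B}}
\def\cE{\mathcal{E}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\hG{\widehat{\Gamma}}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{Non-rigid Julia points of tame rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 37P50; Secondary: 37F20}

\begin{abstract}
We describe the non-rigid part of the Berkovich Julia set of a tame rational map of any degree. Over every field it is attracted to a set which is compact in the hyperbolic metric. Over the Puiseux series and over $\C_p$ it is governed by a Markov map of a finite tree. For quadratic maps over $\C_p$, with $p$ odd, it consists of at most three grand orbits. Three can occur, and over larger fields finiteness can fail.
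\end{abstract}
\maketitle

\section*{Introduction}

Let $K$ be an algebraically closed field, complete for a non-trivial non-Archimedean absolute value. A rational map $\vphi\in K(z)$ of degree $d\ge2$ acts on the Berkovich projective line $\PP$. The non-rigid points of $\PP$ form the hyperbolic space $\HH$, which carries a complete metric $\rho$. The subject of this paper is the set
$$\JH=J(\vphi)\cap\HH$$
of non-rigid Julia points.

For quadratic maps over the completion $\L$ of the field of complex Puiseux series, Kiwi \cite[Theorem~1]{Kiwi} proved that $\JH$ is the union of the grand orbits of at most two periodic orbits, and he identified the tangent maps along them. Nie and Pilgrim \cite{NP} carried his description of the periodic orbits over to bicritical maps over $\L$. Trucco \cite{Tr1} proved that $\JH$ is a finite union of grand orbits for tame polynomials over $\L$, $\C_p$ and similar fields. Rational maps of higher degree behave differently: $\JH$ may contain an arc \cite{FRL}, and it may contain arbitrarily many periodic orbits with non-monomial tangent maps \cite{AC}. Our purpose is to find the form that Kiwi's theorem takes in all degrees and over general fields.

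We call $\vphi$ {\sf tame} if it has finitely many critical points and their convex hull contains the {\sf ramification locus} $\cR=\{x\in\PP\mid\deg_x\vphi\ge2\}$. Every map is tame if the residue characteristic is $0$ or greater than $d$ (see \cite{Fa}). Our first result needs no assumption on the field.

\begin{introtheorem}\label{thm:attractor}
Let $\vphi\in K(z)$ be tame. There is a $\rho$-compact set $\Omega\subset\JH$ with $\vphi(\Omega)=\Omega$ such that
$$\rho(\vphi^n(x),\Omega)\to0\qquad\text{for all }x\in\JH.$$
Moreover, $\JH$ is the $\rho$-closure of the grand orbit of $\Omega$.
\end{introtheorem}

Tameness cannot be omitted. Benedetto's wandering domains \cite{Be1} (see also \cite{RL2}) are bounded by points of $\JH$ whose orbits accumulate at a rigid fixed point, and so are unbounded in $\HH$.

We say that $K$ is of {\sf discrete type} if it has a discretely valued subfield whose algebraic closure is dense in $K$. Both $\L$ and $\C_p$ are of discrete type. Over such fields, the role of Kiwi's two periodic orbits is played by a finite tree.

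\begin{introtheorem}\label{thm:tree}
Let $K$ be of discrete type and let $\vphi\in K(z)$ be tame. There is a finite simplicial tree $\cT\subset\HH$ with type II vertices, on each edge of which $\vphi$ is affine with integer slope, such that the following hold for
$$X=\{x\in J(\vphi)\mid\vphi^n(x)\in\cT\text{ for all }n\ge0\}.$$
\begin{enumerate}
\item Every point of $\JH$ of type II or III eventually maps into $X$. Those of type II are preperiodic. The orbit of every point of $\JH$ of type IV converges to $X$ in the metric $\rho$.
\item The map $\vphi:X\to X$ is a finite-to-one factor of a subshift of finite type. The factor map is one-to-one over the points of type III.
\item Preperiodic points are $\rho$-dense in $\JH$. For all but finitely many periodic orbits in $\JH$, the tangent return map is conjugate to $z^{\pm m}$ for some $m\ge2$.
\item Either $\JH$ is the union of the grand orbits of finitely many periodic orbits, or $\JH$ is uncountable.
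\end{enumerate}
\end{introtheorem}

A map is {\sf bicritical} if it has the form $M\circ z^d\circ N$, where $M$ and $N$ are M\"obius transformations. If the residue characteristic is not $2$, then every quadratic map is bicritical and tame. For bicritical maps the first alternative of (4) always holds.

\begin{introtheorem}\label{thm:bicritical}
Let $K$ be of discrete type and let $\vphi\in K(z)$ be bicritical, of degree not divisible by the residue characteristic. Then $\JH$ is the union of the grand orbits of at most three periodic orbits. If one of them is indifferent, it is the only one. Otherwise, with at most one exception which bounds a fixed Rivera domain, their tangent return maps are conjugate to polynomials.
\end{introtheorem}

In residue characteristic $2$, quadratic maps may have wandering domains \cite{No}. The remaining features of Theorems~\ref{thm:tree} and~\ref{thm:bicritical} are also forced.

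\begin{introtheorem}\label{thm:examples}
\leavevmode
\begin{enumerate}
\item For the cubic map $(z+\tau)/(z(z-1)^2)$ over $\L$, the set $\JH$ contains infinitely many periodic orbits, points of type III, and points of type IV.
\item The quadratic map $(z-1)(25z+23)/(25z^2)$ over $\C_5$ has three repelling periodic orbits in $\JH$.
\item Over any spherically complete, algebraically closed extension of $\C_5$, there is a quadratic rational map with a type II Julia point which is not preperiodic.
\end{enumerate}
\end{introtheorem}

Thus Kiwi's theorem is false for general tame quadratic maps, both in its count and in its finiteness. We do not know whether examples as in (2) and (3) exist for every odd prime.

The plan of bounding orbits in $\HH$ and then passing to algebraic coefficients is due to Trucco \cite{Tr1}, who carried it out for polynomials by means of puzzle pieces. Once the coefficients are algebraic, discreteness of the value group is used in the spirit of Benedetto \cite{Be2}. The main new ingredient is Proposition~\ref{prop:estimate}, a length estimate which requires no puzzle. The proof of Theorem~\ref{thm:bicritical} takes its geometry from \cite[Sections~3 and~5]{Kiwi}, with Theorem~\ref{thm:tree} in place of marked grids.

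Section~\ref{sec:prelim} collects preliminaries. Theorems~\ref{thm:attractor}, \ref{thm:tree} and~\ref{thm:bicritical} are proved in Sections~\ref{sec:attractor}, \ref{sec:discrete} and~\ref{sec:bicritical}. The first two examples close Sections~\ref{sec:discrete} and~\ref{sec:bicritical}, and the third occupies Section~\ref{sec:fibonacci}.

\section{Rational maps on the Berkovich projective line}\label{sec:prelim}

This section fixes notation and records the background that we use. Proofs of the facts labelled (R) and (J) can be found in \cite[Chapters~9 and~10]{BR}, \cite[Chapters~4 and~7--9]{Be3} and \cite{RL1}.

\subsection{Balls and annuli}
We write $\z(a,r)$ for the point associated to the disk $|z-a|\le r$, and $\z_0=\z(0,1)$ for the Gauss point. A {\sf direction} at $x$ is a component of $\PP\setminus\{x\}$. A {\sf ball} $B$ is a direction at a point $\partial B$ of type II or III. Thus balls are open and have convex complements. Two intersecting balls whose union is not $\PP$ are nested. If $e$ is an open arc with endpoints of type II or III, the {\sf annulus} $A(e)$ is the component of the complement of these endpoints which contains $e$.

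\begin{itemize}
\item[(R1)] The map $\vphi$ is continuous and open, and preserves types. It maps each component of the preimage of a connected open set onto that set. The tangent map $T_x\vphi$ on directions is surjective, and it is bijective if $\deg_x\vphi=1$. Every compact arc in $\HH$ is a finite union of arcs on which $\vphi$ is injective and multiplies lengths by a positive integer, which is at most the local degree at interior points. In particular $\vphi$ is $d$-Lipschitz on $\HH$.
\item[(R2)] The image of a ball $B$ is a ball or all of $\PP$. We call $B$ {\sf good} or {\sf bad} accordingly. If $B$ is good, then $\partial\vphi(B)=\vphi(\partial B)$, and $\vphi:B\to\vphi(B)$ has a degree, which bounds the local degrees in $B$. Moreover, balls in $B$ map onto balls, and the preimage in $B$ of a ball in $\vphi(B)$ is a disjoint union of balls. The preimage of a sufficiently small ball around a rigid point is a disjoint union of balls.
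\item[(R3)] An arc with type II endpoints can be cut, at finitely many type II points, into open arcs $e$ such that $\vphi$ maps $A(e)$ onto an annulus with some degree $m(e)$. Then $\vphi$ multiplies lengths in $e$ by $m(e)$, it has local degree $m(e)$ on $e$, and $\vphi(A(e'))=A(\vphi(e'))$ for each subarc $e'\subset e$.
\end{itemize}

\begin{lemma}\label{lem:lift}
Given $x,y\in\HH$, there is $x'\in\vphi^{-1}(y)$ with $\rho(x,x')\le\rho(\vphi(x),y)$.
\end{lemma}

\begin{proof}
Parametrize $[\vphi(x),y]$ by arc length and take a maximal $1$-Lipschitz lift starting at $x$. Its domain is closed because $\HH$ is complete. By (R1), a lift over a proper closed subarc can be prolonged. So the whole arc lifts.
\end{proof}

\subsection{Tame maps}
From now on $\vphi$ is tame. It has at most $2d-2$ critical points.

\begin{lemma}\label{lem:tame}
\leavevmode
\begin{enumerate}
\item An arc whose interior avoids $\cR$ is mapped injectively, preserving lengths. A ball without critical points is mapped in this way onto a ball.
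\item If a ball $B$ is disjoint from $\vphi(\cR)$, then all components of $\vphi^{-1}(B)$ are balls.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (R1), $\vphi$ is a local isometry along such an arc, and a locally injective map from an arc to a tree is injective. A ball $B$ without critical points avoids their convex hull, hence avoids $\cR$. So $\vphi$ is injective on $B\cup\{\partial B\}$, and $\vphi(B)\ne\PP$.

(2) All boundary points of a component $W$ map to $\partial B$. If there were two, then (1) would fail for the arc joining them, whose interior lies in $W$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $v$ be a type II point. There is $\epsilon>0$ with the following property. If $y$ lies in a direction $D$ at $v$ and $\rho(y,v)<\epsilon$, then $\vphi(y)\in T_v\vphi(D)$ and
$$\rho(y,v)\le\rho(\vphi(y),\vphi(v))\le m\,\rho(y,v),$$
where $m$ is the multiplicity of $T_v\vphi$ at $D$. Consequently, an orbit which converges in the metric $\rho$ to a finite forward invariant set of type II points lands in that set.
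\end{lemma}

\begin{proof}
Lemma~\ref{lem:tame} covers the directions without critical points. In each of the finitely many other directions, choose an arc $e$ starting at $v$ as in (R3), so short that $A(e)$ has no critical point. For $y\in A(e)$, the arc $[v,y]$ first follows $e$, where lengths are multiplied by $m$. It may then enter a ball in $A(e)\setminus e$, which maps isometrically into $A(\vphi(e))\setminus\vphi(e)$. This gives the inequalities. For the last assertion, note that the distance from the orbit to the finite set is eventually non-decreasing.
\end{proof}

\subsection{The Julia set}
Write $J=J(\vphi)$. This set is closed and totally invariant.

\begin{itemize}
\item[(J1)] An open set whose iterates together omit infinitely many points is disjoint from $J$.
\item[(J2)] Periodic points in $\JH$ are of type II. A periodic orbit in $\HH$ is {\sf repelling} if it meets $\cR$, and then it lies in $J$. Otherwise it is {\sf indifferent}, and it lies in $J$ if and only if some bad direction of the return map has infinite orbit under the tangent return map.
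\item[(J3)] There is a non-repelling rigid fixed point $a$. Let $U$ be its Fatou component. If $a$ is attracting, then $\vphi$ is not injective on $U$. Otherwise $U$ is a {\sf Rivera domain}: the map $\vphi:U\to U$ is bijective, and $\partial U$ is a non-empty finite union of periodic orbits in $\JH$.
\end{itemize}

\section{The attractor}\label{sec:attractor}

The aim of this section is to prove Theorem~\ref{thm:attractor}. The field $K$ is arbitrary. We fix a finite tree in $\HH$ and pull back the balls that avoid it until they hit it. The point is that the shortest such pullback has bounded degree.

\subsection{Small and large balls}
Choose a finite set $S$ of at least two rigid points which contains the critical points, and whose convex hull $\hG$ contains $\vphi(\cR)$, $\z_0$ and $\vphi(\z_0)$. This is possible because the image of the convex hull of the critical points is a finite tree without type IV points. Choose balls $N_s\ni s$, for $s\in S$, with type II boundaries and disjoint closures, so small that:
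\begin{itemize}
\item they contain neither $\z_0$ nor $\vphi(\z_0)$;
\item $\vphi^{-1}(N_s)$ is a disjoint union of balls;
\item $N_s\cap J=\emptyset$ whenever $s\notin J$.
\end{itemize}
Then $\Gamma=\hG\setminus\bigcup N_s$ is a finite tree in $\HH$. A ball is {\sf small} if it is disjoint from $\Gamma$, and {\sf large} if it meets $\Gamma$ without containing it. Intersecting small balls are nested.

\begin{lemma}\label{lem:small}
\leavevmode
\begin{enumerate}
\item Each component of the preimage of a small ball is a small or a large ball.
\item A ball which meets $J$ has an iterate of positive order that is not contained in a small ball.
\item If a small ball meets $J$, then any critical point in it belongs to $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
A small ball lies in some $N_s$ or is disjoint from $\hG$. This gives (3). It also shows, by (R2) and Lemma~\ref{lem:tame}, that the components of its preimage are balls. They do not contain $\z_0$, because $\vphi(\z_0)\in\Gamma$. This gives (1). Part (2) follows from (J1).
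\end{proof}

A {\sf chain} is a decreasing family of balls $B_t$, indexed by a bounded interval, such that $\rho(\partial B_s,\partial B_t)=|s-t|$. A ball which lies between two members of a chain belongs to the chain. We measure subsets of a chain by the length $|\cdot|$ of the corresponding set of indices.

The large balls are the directions along $\Gamma$ at points of $\Gamma$. They form a finite disjoint union $\cL$ of chains, two for each edge. For $x\in\HH$, the small balls containing $x$ form a chain $\cS_x$ of length $\rho(x,\Gamma)$. We put $\cM_x=\cL\cup\cS_x$.

\subsection{Paths}
An {\sf $x$-path of length $n\ge0$} is a sequence $W_0,\dots,W_n$ of balls meeting $J$ such that $W_0\in\cM_x$ and $W_j=\vphi(W_{j-1})$ is small for $1\le j\le n$. For a small ball $B$, let $\nu_x(B)\le\infty$ be the least length of an $x$-path ending at $B$. A path which attains this value is {\sf minimal}. Since $\cM_{\z_0}=\cL$, the function $\nu=\nu_{\z_0}$ satisfies $\nu_x\le\nu$ for all $x$.

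In each chain of $\cM_x$, the balls at which an $x$-path of length $N$ starts form an interval. Let $m_x(N)$ be the total length of these intervals. They decrease with $N$, and their intersection is empty by Lemma~\ref{lem:small}(2). Therefore
\begin{equation}\label{eq:tail}
m_x(0)<\infty,\qquad\lim_{N\to\infty}m_x(N)=0.
\end{equation}

\begin{proposition}\label{prop:estimate}
For every $x\in\HH$, every chain $\cB$ of small balls, and every $N\ge0$,
$$\bigl|\{B\in\cB\mid N\le\nu_x(B)<\infty\}\bigr|\le d^{2d-1}\,m_x(N).$$
\end{proposition}

The proof rests on two lemmas.

\begin{lemma}\label{lem:pullback}
Let $B$ be a small ball which meets $J$.
\begin{enumerate}
\item Suppose that $\vphi^n(y)\in B$. Then either $\nu(B)\le n$, or for all $0\le j\le n$ the component of $\vphi^{-(n-j)}(B)$ containing $\vphi^j(y)$ is a small ball.
\item If $B'\supset B$ is small, then $\nu_x(B')\le\nu_x(B)$.
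\end{enumerate}
\end{lemma}

\begin{proof}
For (1), pull $B$ back one step at a time along the orbit of $y$. By Lemma~\ref{lem:small}(1), the first pullback which is not a small ball is a large ball, and a path to $B$ starts there.

For (2), let $W_0,\dots,W_n=B$ be an $x$-path and apply (1) to $B'$ and a point $y\in W_0$. In the first case $\nu_x(B')\le n$. In the second case $W_0$ lies in a small pullback $W_0'$ of $B'$. Then $W_0\in\cS_x$, so $W_0'\in\cS_x$, and again $\nu_x(B')\le n$.
\end{proof}

\begin{lemma}\label{lem:disjoint}
The small balls of a minimal $x$-path $W_0,\dots,W_n$ are pairwise disjoint. Hence $\vphi^n:W_0\to W_n$ has degree at most $d^{2d-1}$.
\end{lemma}

\begin{proof}
Initial parts of a minimal path are minimal, so $\nu_x(W_j)=j$ whenever $W_j$ is small. Suppose that $W_i$ and $W_j$ are small and intersect, with $i<j$. If $W_i\subset W_j$, then Lemma~\ref{lem:pullback}(2) gives $j\le i$, which is false. If $W_j\subset W_i$, then every iterate of $W_i$ lies in one of the small balls $W_i,\dots,W_{j-1}$, contrary to Lemma~\ref{lem:small}(2).

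Thus at most $2d-2$ of the balls $W_1,\dots,W_{n-1}$ contain a critical point. On the others $\vphi$ is injective.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:estimate}]
Let $\cM^n$ be the set of balls at which there starts a minimal $x$-path of length $n$ ending in $\cB$. The sets $\cM^n$ are pairwise disjoint. Indeed, a ball in two of them would start a minimal path passing through two members of $\cB$. These are nested, contrary to Lemma~\ref{lem:disjoint}.

Next, $\cM^n$ meets each chain of $\cM_x$ in an interval. To see this, let $W\subset W'\subset W''$ belong to one chain, with $W,W''\in\cM^n$. Then $W'$ starts a path of length $n$, and $\vphi^n(W')$ lies between $\vphi^n(W)$ and $\vphi^n(W'')$. So $\vphi^n(W')\in\cB$, and $\nu_x(\vphi^n(W'))=n$ by Lemma~\ref{lem:pullback}(2).

By Lemma~\ref{lem:disjoint}, (R1) and (R2), the map $\vphi^n$ multiplies the length of each of these intervals by at most $d^{2d-1}$. Their images cover $\{B\in\cB\mid\nu_x(B)=n\}$. This set therefore has length at most $d^{2d-1}|\cM^n|$. Finally $\sum_{n\ge N}|\cM^n|\le m_x(N)$, by disjointness.
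\end{proof}

\subsection{Proof of Theorem~\ref{thm:attractor}}
Let $\cK$ be the $\rho$-closure of
$$\Gamma\cup\{\partial B\mid B\text{ is small and }\nu(B)<\infty\}.$$

\begin{proposition}\label{prop:compact}
The set $\cK$ is $\rho$-compact, and $\rho(\vphi^n(x),\cK)\to0$ for all $x\in\JH$.
\end{proposition}

\begin{proof}
Let $\nu(B)<\infty$, and consider the chain of small balls containing $B$. Its largest member has its boundary in $\Gamma$. A member with $\nu=j$ has its boundary in $\vphi^j(\Gamma)$. The members with $\nu\ge N$ form a final interval, of length at most $d^{2d-1}m_{\z_0}(N)$. Hence $\cK$ lies within this distance of the compact set $\Gamma\cup\dots\cup\vphi^N(\Gamma)$. By \eqref{eq:tail}, $\cK$ is totally bounded, and therefore compact.

Now let $x\in\JH$ and write $x_n=\vphi^n(x)$. By Lemma~\ref{lem:pullback}(1), $\nu_x\le n$ on the chain $\cS_{x_n}$. Proposition~\ref{prop:estimate} gives
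$$\rho(x_n,\Gamma)=|\cS_{x_n}|\le d^{2d-1}m_x(0)\qquad\text{for all }n.$$
Fix a number $R$ greater than this bound. For each critical point $c\in J$, let $B_c$ be the small ball containing $c$ with $\rho(\partial B_c,\Gamma)=R$. By Lemma~\ref{lem:small}(2) there is $N$ such that each $B_c$ has an iterate of order at most $N$ which is not contained in a small ball.

Consider an $x$-path $W_0,\dots,W_n$ with $W_0\in\cS_x$, so that $x_j\in W_j$. If $W_j$ contains a critical point $c$, then $c\in J$ by Lemma~\ref{lem:small}(3), and $W_j\supset B_c$. Hence $n-j<N$. It follows that $\vphi^n$ has degree at most $d^N$ on $W_0$.

The members of $\cS_{x_n}$ with $\nu=\infty$ form a final interval, of length at least $\rho(x_n,\cK)$. By Lemma~\ref{lem:pullback}(1), each of them is the end of a path of the kind just considered. Therefore $\rho(x_n,\cK)\le d^Nm_x(n)$, which tends to $0$.
\end{proof}

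\begin{proof}[Proof of Theorem~\ref{thm:attractor}]
By Proposition~\ref{prop:compact}, the orbit of each $x\in\JH$ is relatively $\rho$-compact. Let $\omega(x)$ be its limit set for the metric $\rho$. Then $\omega(x)\subset\cK\cap J$, we have $\vphi(\omega(x))=\omega(x)$, and the orbit converges to $\omega(x)$. Let $\Omega\subset\cK$ be the closure of the union of all the sets $\omega(x)$. It is compact, $\vphi(\Omega)=\Omega$, and it attracts every point of $\JH$. By Lemma~\ref{lem:lift},
$$\rho(x,\vphi^{-n}(\Omega))\le\rho(\vphi^n(x),\Omega)\to0,$$
which gives the last assertion.
\end{proof}

\section{Maps over fields of discrete type}\label{sec:discrete}

The aim of this section is to prove Theorem~\ref{thm:tree}. We keep the notation $\hG$, $\cK$, $\Omega$ and $\omega(x)$, and we fix a discretely valued subfield $k_0\subset K$ with dense algebraic closure.

\subsection{A simplicial structure}
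Let $k\subset K$ be a finite extension of $k_0$. The set
$$\Delta_k=\{\z(a,r)\mid a\in k,\ r>0\}$$
is a simplicial tree with vertex set $V_k=\{\z(a,r)\mid a\in k,\ r\in|k^\times|\}$. All its edges have the same length, and it is $\rho$-closed. Edges will always be open arcs. Each type II point lies in some $V_k$, and each type III point lies in some $\Delta_k$.

Let $\Lambda=\{y\mid\rho(y,\z_0)\le R\}$, where $R$ is a multiple of the edge length of $\Delta_{k_0}$, so large that $\Lambda$ contains the $1$-neighborhood of $\cK$. Every orbit in $\JH$ eventually stays in $\Lambda$. An edge of $\Delta_k$ which meets $\Lambda$ is contained in $\Lambda$.

\begin{proposition}\label{prop:simplicial}
There is a finite extension $k_1$ of $k_0$ such that the following hold for every finite extension $k$ of $k_1$.
\begin{enumerate}
\item $\vphi(V_k\cap\Lambda)\subset V_k$.
\item $\hG\cap\Lambda$ is a finite subcomplex of $\Delta_k$.
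\item For each edge $e\subset\Lambda$ of $\Delta_k$, the annulus $A(e)$ is mapped onto $A(\vphi(e))$ with some degree $m(e)$, and $m(e)=1$ unless $e\subset\hG$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $\vphi=a\prod(z-a_i)/\prod(z-b_j)$. Let $\psi$ be obtained by replacing $a$, $a_i$ and $b_j$ with nearby elements algebraic over $k_0$. For $y\in\Lambda$ and $b\in K$ we have $|z-b|_y\ge e^{-R}$. So we can make $|\psi/\vphi-1|_y$ uniformly as small as we wish on $\Lambda$. Since $\vphi(\Lambda)$ is bounded in $\HH$, we can arrange that $|\psi-\vphi|_y<\diam\vphi(y)$ on $\Lambda$. Then $|\psi-b|_y=|\vphi-b|_y$ for all $b\in K$. That is, $\psi=\vphi$ on $\Lambda$.

Suppose that $\psi\in k(z)$ and $y\in V_k\cap\Lambda$. After an affine change of the source coordinate over $k$, we may assume that $y=\z_0$. The numbers $|\psi-b|_y$ with $b\in k$ lie in $|k^\times|$ and are bounded away from $0$. So they have a minimum $|c|$, attained at some $b$, with $c\in k$. By minimality, the reduction of $(\psi-b)/c$ is not constant. Hence $\vphi(y)=\z(b,|c|)\in V_k$, which is (1).

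The finite tree $\hG\cap\Lambda$ has type II vertices. Cut its edges as in (R3), and take $k_1$ so large that $\psi\in k_1(z)$ and all the resulting vertices lie in $V_{k_1}$. This gives (2), and also (3) for $e\subset\hG$. Any other edge $e\subset\Lambda$ is disjoint from $\hG$. Since $\hG$ is connected and contains $\z_0$, the annulus $A(e)$ is disjoint from $\hG$ too. So it lies in a ball without critical points, and Lemma~\ref{lem:tame} applies.
\end{proof}

For such a field $k$, the image of an edge $e\subset\Lambda$ consists of $m(e)$ consecutive edges and the vertices between them. We call $e$ {\sf ramified} if $m(e)\ge2$. There are finitely many ramified edges, and they lie in $\cR$.

\begin{lemma}\label{lem:edge}
Suppose that an edge $e$ contains a Julia point whose orbit stays in $\Lambda$. Then for some $n\ge0$ the sets $e,\vphi(e),\dots,\vphi^n(e)$ are edges in $\Lambda$, and the last one is ramified.
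\end{lemma}

\begin{proof}
Otherwise all the $\vphi^n(e)$ are unramified edges in $\Lambda$. The iterates $\vphi^n(A(e))=A(\vphi^n(e))$ then omit $V_k$, contrary to (J1).
\end{proof}

\subsection{The tree}
Fix $k=k_1$. Let $\cE$ be the set of edges which occur in some sequence $e_0,\dots,e_n$ of edges in $\Lambda$, with $n\ge0$, such that $e_{j+1}\subset\vphi(e_j)$ and both $e_0$ and $e_n$ are ramified. Between two consecutive ramified edges, such a sequence is determined by its first step. So $\cE$ is finite. The set $\Omega\cap V_k$ is finite as well, because $\Omega$ is compact.

Let $\cT\subset\Lambda$ be a finite subtree of $\Delta_k$ which contains $\cE$ and $\Omega\cap V_k$. Define $X$ as in Theorem~\ref{thm:tree}. It is compact and forward invariant.

\begin{lemma}\label{lem:omega}
$\Omega\subset X$.
\end{lemma}

\begin{proof}
We have $\Gamma\subset\Delta_k$ and $\vphi(\Delta_k\cap\Lambda)\subset\Delta_k$. The boundary points of the balls of a $\z_0$-path lie in $\cK\subset\Lambda$, so by induction they lie in $\Delta_k$. Hence $\Omega\subset\cK\subset\Delta_k$. As $\Omega$ is invariant, it suffices to show that an edge $e$ containing a point $y\in\Omega$ belongs to $\cE$.

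By Lemma~\ref{lem:edge}, $e$ leads to a ramified edge. Choose a backward orbit $y=y_0,y_1,\dots$ in $\Omega$. No $y_j$ is a vertex, so $y_j$ lies in an edge $e_j$, and $e_j\subset\vphi(e_{j+1})$. Suppose that no $e_j$ is ramified. Then all the $y_j$ are at the same distance $\eta>0$ from $V_k$, and those in different edges are at least $2\eta$ apart. By compactness, two of the edges $e_j$ coincide. This gives a cycle of unramified edges meeting $\Omega$, contrary to Lemma~\ref{lem:edge}. So some $e_j$ is ramified, and $e\in\cE$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tree}}

\begin{proof}[Proof of (1)]
By Lemma~\ref{lem:omega}, every orbit in $\JH$ converges to $X$. Let $x\in\JH$ be of type II or III. Replacing $x$ by an iterate, assume that its orbit stays in $\Lambda$.

If $x$ is of type II, choose a finite extension $k'$ of $k$ with $x\in V_{k'}$. The orbit of $x$ is a relatively compact subset of the uniformly discrete set $V_{k'}$. So it is finite, and it lands in $\Omega\subset X$.

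If $x$ is of type III, choose $k'$ with $x\in\Delta_{k'}$. By Lemma~\ref{lem:edge} for $k'$, some iterate $y$ of $x$ lies in $\cR\cap\Lambda\subset\Delta_k$. Being of type III, $y$ lies in an edge of $\Delta_k$, and this edge is ramified. By Lemma~\ref{lem:edge} for $k$, the edges containing the iterates of $y$ all belong to $\cE$. Hence $y\in X$.
\end{proof}

\begin{proof}[Proof of (2)]
Take as symbols the vertices and edges of $\cT$ which meet $X$, and allow the transition $\sigma\to\sigma'$ when $\sigma'\subset\vphi(\sigma)$. Let $\Sigma$ be the resulting one-sided subshift of finite type. Every point of $X$ has an itinerary in $\Sigma$.

For an allowed word $\sigma_0\cdots\sigma_n$, the set
$$I(\sigma_0\cdots\sigma_n)=\{y\mid\vphi^j(y)\in\sigma_j\text{ for }0\le j\le n\}$$
is a point or an open arc, and $\vphi^n$ maps it bijectively onto $\sigma_n$. It meets $X$, because $\sigma_n$ does. By Lemma~\ref{lem:edge} there is $L$ such that every allowed word of $L$ edges contains a ramified edge. So the diameter of $I(\sigma_0\cdots\sigma_n)$ is $O(2^{-n/L})$. For $\sigma\in\Sigma$, the closures of these sets therefore shrink to a point $\pi(\sigma)\in X$. The map $\pi:\Sigma\to X$ is continuous and onto, and it semiconjugates the shift to $\vphi$.

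Distinct words of the same length give disjoint sets $I$. So a point of valence $v$ in $\cT$ lies in the closure of at most $v+1$ of them, and it has at most $v+1$ preimages under $\pi$. A type III point is interior to its own arc $I$ for every $n$, so it has only one preimage.
\end{proof}

\begin{proof}[Proof of (3)]
Eventually periodic sequences are dense in $\Sigma$, so preperiodic points are dense in $X$. By (1) and Lemma~\ref{lem:lift}, they are dense in $\JH$.

All periodic orbits in $\JH$ lie in $X$, and all but finitely many of them avoid the vertices of $\cT$. At a type II point of an edge $e$, the tangent map has degree $m(e)$ and is totally ramified at both directions along $e$. So the tangent return map of such an orbit preserves a pair of directions and is totally ramified at both. Its degree $m$ is at least $2$ by Lemma~\ref{lem:edge}. Hence it is conjugate to $z^{\pm m}$.
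\end{proof}

\begin{proof}[Proof of (4)]
Assume that $\JH$ is countable. By (2), so is $\Sigma$. Then each strongly connected component of the transition graph which carries a loop is a single loop. Thus $\Sigma$ has finitely many periodic orbits, and every sequence lands on one of them. The same follows for $X$. It remains to show that every $x\in\JH$ is preperiodic.

Suppose that $x$ is not. The set $\omega(x)\subset X$ contains a periodic point $v$, say of period $q$. Put $g=\vphi^q$. After replacing $x$ by an iterate, the $g$-orbit of $x$ accumulates at $v$. By Lemma~\ref{lem:local} it does not converge to $v$. So there are $\delta>0$ and finite segments $P_1,P_2,\dots$ of this orbit such that $P_j$ begins and ends within $2^{-j}\delta/8$ of $v$, and contains a point at distance greater than $\delta$ from $v$.

For a set $A$ of positive integers, concatenate the segments $P_j$, replacing $P_j$ by a constant segment $v,\dots,v$ of the same length whenever $j\notin A$. We get a sequence $(y_n)$ in $\JH$ whose errors $\epsilon_n=\rho(g(y_n),y_{n+1})$ have sum at most $\delta/4$. Using Lemma~\ref{lem:lift} backwards, construct inductively finite $g$-orbits $y^N_0,\dots,y^N_N=y_N$ with $\rho(y^{N+1}_n,y^N_n)\le\epsilon_N$ for $n\le N$. They converge to a $g$-orbit in $\JH$ which stays within $\delta/4$ of $(y_n)$. Different sets $A$ give different orbits. So $\JH$ is uncountable, a contradiction.
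\end{proof}

The following criterion will be needed for bicritical maps.

\begin{lemma}\label{lem:finite}
If $x\in\JH$ and $\omega(x)\cap\cR$ is finite, then $x$ is preperiodic.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:edge}, an edge of $\cT$ which meets $\omega(x)$ is mapped injectively into $\cR$ by some $\vphi^n$ with $n\ge0$. So $\omega(x)$ is finite. Its points are periodic, hence of type II, and Lemma~\ref{lem:local} applies.
\end{proof}

\subsection{Example}
We prove Theorem~\ref{thm:examples}(1). The idea of perturbing $1/(z-1)^2$ comes from Godillon's construction of buried Julia components \cite{Go}. Normalize $|\tau|=e^{-1}$ and let
$$f(z)=\frac{z+\tau}{z(z-1)^2},\qquad f(z)-1=\frac{\tau+2z^2-z^3}{z(z-1)^2}.$$
The reduction of $f$ is $1/(z-1)^2$, so $\z_0$ is a repelling fixed point. The convex hull $Y$ of $\{0,1,\infty\}$ is parametrized by $a_s=\z(1,e^{-s})$, $b_s=\z(0,e^{s})$ and $c_s=\z(0,e^{-s})$, with $s\ge0$. We have
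$$f(a_s)=b_{2s},\qquad f(b_s)=c_{2s},\qquad
f(c_s)=\begin{cases}a_{\min(s,1-s)}&\text{if }s\le1,\\ b_{s-1}&\text{if }s\ge1.\end{cases}$$
So $f^3$ acts on $\{c_s\mid0\le s\le1\}$ as $s\mapsto4\min(s,1-s)$. The points which stay in this arc form a Cantor set in which preimages of $\z_0$ are dense. This Cantor set lies in $J$. It contains infinitely many periodic orbits and uncountably many type III points.

Let $D$ and $D'$ be the directions of $1$ and $2$ at $\z_0$. The critical points of $f$ are $1$, $\infty$, and two points in directions off $Y$ at $c_{1/2}$. So $f$ maps $D'$ isometrically onto $D$. For $j\ge1$, the point $a_{4^{-j}}$ reaches $\z_0$ in $3j$ steps, without passing through $c_{1/2}$. Choose a direction $E_j$ at this point which the tangent map of $f^{3j}$ sends to $D'$. Since $f(Y)\subset Y$, neither $E_j$ nor the intermediate directions point along $Y$. So they contain no critical points, and $f^{3j+1}:E_j\to D$ is an isometry. Let $g_j$ be its inverse, extended by $g_j(\z_0)=a_{4^{-j}}$. Note that $\overline{E_j}\subset D$.

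The Julia points $x_n=g_1\circ\dots\circ g_n(\z_0)$ satisfy $\rho(x_{n-1},x_n)=4^{-n}$. They converge to a point $x\in\JH$ whose orbit visits every $E_j$. The $E_j$ are distinct components of $\PP\setminus Y$, and a finite tree meets only finitely many such components. So the orbit of $x$ does not eventually stay in a finite tree. By Theorem~\ref{thm:tree}(1), $x$ is of type IV. \qed

\section{Bicritical maps}\label{sec:bicritical}

In this section $\vphi$ is as in Theorem~\ref{thm:bicritical}. Its ramification locus is the arc $\cR=[c_1,c_2]$ joining the critical points, and $\vphi^{-1}(\vphi(\cR))=\cR$. At a non-rigid point of $\cR$ every direction is good. The two directions along $\cR$ have multiplicity $d$, and the others have multiplicity $1$. At a point outside $\cR$, only the direction containing $\cR$ can be bad, and by Lemma~\ref{lem:tame} the tangent map sends it to the direction containing $\vphi(\cR)$.

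\subsection{Maps with an indifferent periodic orbit}
The next argument follows \cite[Lemma~3.4]{Kiwi}.

\begin{lemma}\label{lem:indifferent}
If $\JH$ contains an indifferent periodic orbit $\cO$, then $\JH$ is the grand orbit of $\cO$.
\end{lemma}

\begin{proof}
By (J2) there is an orbit $D_0,D_1,\dots$ of pairwise distinct directions at points of $\cO$, at least one of which is bad. Let $D_j$ be the last bad one. Then $D_{j+1}\supset\vphi(\cR)$, and $\vphi(D_i)=D_{i+1}$ for $i>j$. None of these balls meets $\cO$, since otherwise all later ones would, while only finitely many directions at points of $\cO$ meet $\cO$. So they are pairwise disjoint, and $D_{j+1}$ is a Fatou component with boundary in $\cO$.

This component is the one containing $\vphi(\cR)$, so $\cO$ is the only indifferent periodic orbit in $\JH$. Also $J\cap\cR=\emptyset$. Hence there is no repelling periodic orbit in $\HH$, and Lemma~\ref{lem:finite} concludes the proof.
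\end{proof}

\subsection{Maps without an indifferent periodic orbit}
Assume now that all periodic orbits in $\JH$ are repelling. Let $a$ and $U$ be as in (J3), and let $\xi$ be the first point of $\cR$ on the arc from $a$ to $c_1$.

If $a$ is attracting, then $U$ meets $\cR$, by (J3) and Lemma~\ref{lem:tame}. So $[a,\xi]\subset U$. In this case put $G=\emptyset$.

If $a$ is indifferent, then $U$ is disjoint from $\cR$, so $\overline U\cap\cR\subset\{\xi\}$. Every periodic orbit in $\partial U$ meets $\cR$. Hence $\partial U$ is a single periodic orbit $\cO$, it contains $\xi$, and $[a,\xi[\,\subset U$. In this case let $G$ be the grand orbit of $\cO$.

\begin{lemma}\label{lem:leaves}
Let $y\in\JH\setminus G$. Every direction at $y$ not containing $a$ lies in the Fatou set, and is mapped onto a direction at $\vphi(y)$ not containing $a$. Consequently $(\JH\setminus G)\cap\cR$ has at most two points.
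\end{lemma}

\begin{proof}
Let $Z$ be the union of the images of $[a,\xi]$ under the deck transformations of $\vphi$. These transformations fix $\xi$ and preserve $J$. So $Z$ is connected, contains $\vphi^{-1}(a)$, and does not contain $y$. A direction at $y$ not containing $a$ is therefore disjoint from $Z$. Its image omits $a$, and so it is a direction at $\vphi(y)$ not containing $a$. By induction all its iterates omit $U$, and it lies in the Fatou set. In particular, each of the arcs $[\xi,c_1]$ and $[\xi,c_2]$ contains at most one point of $\JH\setminus G$.
\end{proof}

\begin{lemma}\label{lem:away}
If $x\in\JH\setminus G$, then $\omega(x)\cap G=\emptyset$.
\end{lemma}

\begin{proof}
Otherwise $a$ is indifferent, and the orbit of $x$ comes arbitrarily close to $\cO$. For $w\in\cO$, let $D_w$ be the direction at $w$ containing $U$. Every other direction at $w$ is good. Choose $\epsilon$ as in Lemma~\ref{lem:local} for all points of $\cO$, and so small that points of $D_w$ within $\epsilon$ of $w$ belong to $U$.

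Take an iterate $y$ of $x$ and $v\in\cO$ with $0<\rho(y,v)<\epsilon/d^2$. Let $B_0$ be the direction at $v$ containing $y$, and let $B_1,B_2,\dots$ be its images under the tangent maps. If no $B_j$ is one of the $D_w$, then $\vphi^j(B_0)=B_j$ omits $U$ for all $j$. This is impossible, since $y\in J$. So let $n$ be the first index with $B_n=D_w$ for some $w$. The directions $B_0,\dots,B_{n-1}$ are distinct. Hence at most two of them have multiplicity $d$, and the others have multiplicity $1$. By Lemma~\ref{lem:local}, $\vphi^n(y)\in D_w$ and $\rho(\vphi^n(y),w)<\epsilon$. Thus $\vphi^n(y)\in U$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bicritical}]
By Lemma~\ref{lem:indifferent}, we may assume that all periodic orbits in $\JH$ are repelling. Let $x\in\JH\setminus G$. By Lemmas~\ref{lem:leaves} and~\ref{lem:away}, the set $\omega(x)\cap\cR$ has at most two points. So $x$ is preperiodic, by Lemma~\ref{lem:finite}. It lands on a periodic orbit through one of the at most two points of $(\JH\setminus G)\cap\cR$. Together with $\cO$, this leaves at most three periodic orbits.

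Along a periodic orbit outside $G$, Lemma~\ref{lem:leaves} shows that the direction of $a$ is totally invariant under the tangent return map. That map is therefore conjugate to a polynomial.
\end{proof}

\subsection{Example}
We prove Theorem~\ref{thm:examples}(2). Normalize $|5|=1/5$ and let
$$f(z)=\frac{(z-1)(25z+23)}{25z^2}=1-\frac{2}{25z}-\frac{23}{25z^2},\qquad f'(z)=\frac{2(z+23)}{25z^3}.$$
Thus $\cR=[0,-23]$. A direct computation gives the periodic orbits
\begin{gather*}
\z(0,1)\mapsto\z(0,5^2)\mapsto\z(0,1),\\
\z(0,5^{-2})\mapsto\z(0,5^6)\mapsto\z(1,5^{-4})\mapsto\z(0,5^{-2}),\\
\z(-23,5^{-1})\mapsto\z(\tfrac{12}{25},1)\mapsto\z(5,5^{-2})\mapsto\z(\tfrac{2}{625},5^3)\mapsto\z(-24,5^{-3})\mapsto\z(-23,5^{-1}).
\end{gather*}
For the last one, the first step follows from $f(z)=\frac{576}{575}-\frac{23}{25}\bigl(\frac1z+\frac1{23}\bigr)^2$. On the next four disks $|f'|$ is constant, equal to $5^{-2}$, $5^5$, $5^{-6}$ and $5^2$ respectively. Their centers map to $-\frac{455}{144}$, $\frac{592}{625}$, $-24-\frac{23}{4}5^6$ and $\frac{577}{576}$. The first point of each orbit lies in $\cR$, so all three orbits are repelling. \qed

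\smallskip
Over $\L$ a third orbit is excluded because the tangent return map along $\partial U$ has a multiple fixed point, and hence a critical point with infinite orbit \cite[Lemma~5.1]{Kiwi}. In positive residue characteristic both critical directions can land on that fixed point.

\section{A quadratic map with a wandering Julia point}\label{sec:fibonacci}

The aim of this section is to prove Theorem~\ref{thm:examples}(3). We make one critical point map onto the other, which creates a return map of degree four, and we then impose Fibonacci recurrence. This combinatorics goes back to Branner and Hubbard \cite{BH}. Trucco \cite{Tr2} used it to construct non-Archimedean polynomials with wandering domains.

Let $K\supset\C_5$ be spherically complete and algebraically closed, with ring of integers $\go$. A {\sf unit} is an invertible element of the Tate algebra $\go\langle\la,z\rangle$, that is, an element whose reduction is a non-zero constant. If $\Phi=zu$ with $u$ a unit, then $\Phi$ has a compositional inverse in $z$ of the same form, and $\Phi(y)-\Phi(y')$ is $y-y'$ times a unit. An element of $\go\langle\la\rangle$ whose reduction has degree one is a coordinate on $\go$.

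Consider the family, with parameter $r$,
$$f(z)=\frac{(z-a)(z-b)}{z^2},\qquad a=-\frac{(1-r)^2}{4},\qquad b=\frac ar.$$
Its critical points are $0$ and $c=2a/(1+r)$. We have $f(z)=b+ab\,(1/z-1/c)^2$, and $c\mapsto b\mapsto0\mapsto\infty\mapsto1$.

A {\sf stage} consists of a closed disk of parameters with a coordinate $\la\in\go$, an affine coordinate $z$ centered at $c$, integers $m,k\ge1$, and constants $\alpha,\beta$ with $0<|\alpha|,|\beta|<1$, such that in these coordinates
\begin{equation}\label{eq:stage}
f^m(\alpha z)=h+\alpha\beta\la+z^4u,\qquad f^k(h+\beta z)=zu'.
\end{equation}
Here $u$, $u'$ and $h$ are units, and $h$ depends only on $\la$.

\begin{lemma}\label{lem:base}
There is a stage with $\alpha^4=\beta=5$, whose dynamical coordinate is a translate of the original one. For its parameters, $\z_0$ is a repelling periodic point.
\end{lemma}

\begin{proof}
Let $\alpha^4=5$ and put $r=5/(3+\alpha\la)$. Then $r/5$, $a$, $5b$ and $c$ are units, with $a\equiv1$ and $c\equiv2$ modulo $5$. We have $\z_0\mapsto\z(0,5)\mapsto\z_0$ and $\z_0\in[0,c]$, which gives the last assertion.

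In the original coordinate, $\Phi(z)=f(a+5z)$ is $z$ times a unit. We find successively, with units $u_i$,
\begin{gather*}
f(c+\alpha z)=b(1+\alpha^2z^2u_1),\qquad f^2(c+\alpha z)=\alpha^2z^2u_2,\\
1/f^3(c+\alpha z)=25z^4u_3,\qquad f^4(c+\alpha z)=1+5z^4u_4.
\end{gather*}
Since $f(1+5y)=\Phi\bigl((1-a)/5+y\bigr)$, it follows that $f^5(c+\alpha z)=f(1)+z^4u_5$. Moreover
$$f(1)=\tfrac14(1+\alpha\la+r)(r-a)\equiv1+\alpha\la\pmod5.$$

Put $g=f(1)-c$ and $h=a-c+5\Phi^{-1}(c)$. Then $h$ is a unit. After translating $c$ to the origin, $f^5(\alpha z)=g+z^4u_5$, and $f(h+5z)$ is $z$ times a unit. Finally $g-h\equiv\alpha\la$ modulo $5$, so $(g-h)/\alpha$ is a coordinate on $\go$. Restrict to the disk $|g-h|\le|5\alpha|$ and take $(g-h)/(5\alpha)$ as its coordinate.
\end{proof}

\begin{lemma}\label{lem:step}
Given a stage, there is a stage on a smaller parameter disk, with dynamical coordinate $z/\alpha$ and with constants $\hat\beta=\alpha$ and $\hat\alpha$, where $\hat\alpha^4=\alpha\beta$.
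\end{lemma}

\begin{proof}
Let $\hat f(z)=\alpha^{-1}f(\alpha z)$ and $Q(z)=f^m(\alpha z)$, so that $\hat f^m=Q/\alpha$. By \eqref{eq:stage}, $Q(\hat\alpha z)=h+\alpha\beta y$, where $y=\la+z^4u(\la,\hat\alpha z)$. Hence
$$\hat f^{m+k}(\hat\alpha z)=y\,u'(\la,\alpha y)=\hat g+z^4\hat u,$$
where $\hat u$ is a unit and $\hat g=\la\,u'(\la,\alpha\la)$.

The reduction of $Q$ is $\tilde h+\tilde uz^4$, whose roots are simple and non-zero. By Hensel's lemma there is a unit $\hat h\in\go\langle\la\rangle$ with $Q(\hat h)=0$, and $Q'(\hat h)$ is a unit. So $\hat f^m(\hat h+\alpha z)$ is $z$ times a unit. The reduction of $\hat g-\hat h$ has degree one. Restrict to the disk $|\hat g-\hat h|\le|\hat\alpha\hat\beta|$ and take $(\hat g-\hat h)/(\hat\alpha\hat\beta)$ as its coordinate. Then \eqref{eq:stage} holds for $\hat f$, with $(m+k,m)$ in place of $(m,k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:examples}(3)]
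The two lemmas give stages numbered by $n\ge0$, with data $m_n$, $\alpha_n$ and nested parameter disks. By spherical completeness these disks have a common point. Let $f$ be the corresponding map.

Write $|\alpha_n|=5^{-s_n}$. Then $s_0=1/4$ and $4s_{n+1}=s_n+s_{n-1}$, where $s_{-1}=1$. The roots of $4t^2-t-1$ have modulus less than $1$, so $\sum_{n\ge0}s_n$ converges. Summing the recurrence shows that the sum is $1$.

Let $V_n$ be the closed Berkovich unit disk in the coordinate of stage $n$. Its boundary is $v_n=\z(c,|\alpha_0\cdots\alpha_{n-1}|)$. By \eqref{eq:stage}, $f^{m_n}(v_{n+1})=v_n$. Since $v_0=\z_0\in J$, all the $v_n$ belong to $J$. So does their limit, the type II point $x=\z(c,1/5)$.

In the coordinate of stage $n$, the map $f^{m_n}$ sends $V_{n+2}$ into the disk $|z-h|\le|\alpha\beta|$, and $|h|=1$. As $x\in V_{n+2}$, we get $f^{m_n}(x)\in V_n\setminus V_{n+1}$ for every $n$. These sets are pairwise disjoint. Hence the orbit of $x$ is infinite.
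\end{proof}

\end{document}
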